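\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gn}{\mathscr{G}_n}
\newcommand{\TV}{\mathrm{TV}}

\begin{document}

\title{The Distortion of Graph Edit Distance is Nearly Linear}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This article determines, up to logarithmic factors, how accurately unlabelled networks can be represented by vectors. We show that every embedding into $L_1$ of the edit distance on unlabelled $n$-vertex graphs has distortion $\Omega(n)$. We also construct an embedding into $L_1$ with distortion $O(n\log n\log\log n)$ and one into Hilbert space with distortion $O(n\log^3 n)$. The best earlier bounds for $L_1$ that we know of were polylogarithmic from below and quadratic from above. The lower bound holds for graphs of bounded degree, where it is sharp: no embedding improves by more than a constant factor on placing all graphs at the same distance. For the Procrustes distance between unlabelled graphs, the Euclidean distortion is $n^{1/2+o(1)}$. Our embeddings replace each graph by a probability distribution, designed so that the entropy of the hidden labelling decreases as the distances of interest grow.
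\end{abstract}

\section{Introduction}\label{s:intro}

This article is concerned with vector representations of networks whose vertices carry no labels. Such networks arise in chemistry and pattern recognition, and in any study in which different networks are observed on different individuals. A standard way to compare two of them is the \emph{edit distance}, the least number of edge insertions and deletions that make one isomorphic to the other (Sanfeliu and Fu, 1983). Its Euclidean counterpart, the \emph{Procrustes distance}, underlies the theory of Fr\'echet means of unlabelled networks (Jain and Obermayer, 2009; Kolaczyk et al., 2020).

Most methods for averaging, clustering and searching work with vectors. It is therefore common to map graphs into a normed space first, using subgraph counts, a graph kernel or a neural network. This practice raises two questions:
\begin{enumerate}
\item How well can any such map preserve the edit distance, if neither its dimension nor its running time is restricted?
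\item Which graphs, and which range of distances, are responsible for the loss?
\end{enumerate}

We show that the least possible distortion on $n$-vertex graphs is $n$, up to logarithmic factors, in every $L_p$ with $1\le p\le2$. For comparison, the edit distance between \emph{labelled} graphs embeds isometrically into $L_1$. The loss in $L_1$ occurs at distances close to $n$, and graphs of bounded degree already exhibit it.

The closest earlier work is that of Khot and Naor (2006), who studied quotients of the Hamming cube. Their theorem on transitive groups of coordinate permutations gives a lower bound of order $\log n$ for embedding unlabelled graphs into $L_1$. The influence inequality of Bourgain and Kalai (1997) raises this to nearly $\log^2n$. The only upper bound we know of is $O(n^2)$, which follows from the diameter of the space or from the theorem of Bourgain (1985). Euclidean orbit spaces have been studied by Eriksson-Bique (2018), who proved that their distortion is finite, and by Blum-Smith et al.\ (2025), who developed general tools for estimating it. To our knowledge, the rate of growth for graphs has remained open for both distances.

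Our proofs borrow from several literatures. The lower bound uses the Fourier argument that Khot and Naor (2006) gave for the quotient of the cube by a linear code. We realise such a quotient by graphs, using the parity gadgets of Cai et al.\ (1992); O'Donnell et al.\ (2014) used related gadgets for approximate isomorphism. The upper bounds identify a vertex by its adjacencies to a few chosen vertices, as in Babai et al.\ (1980) and Fischer and Matsliah (2008). They also use coordinate sampling in the manner of Kushilevitz et al.\ (2000), correlated rounding in the manner of Kleinberg and Tardos (2002), and an inequality of Pikhurko (2010).

The contributions of this article are the following: (1) a family of bounded-degree graphs, typically at distance $\Omega(n)$ from one another, whose images under any $1$-Lipschitz map into $L_1$ are at average distance $O(1)$; (2) a randomised representation of graphs that has low entropy and changes little under a single edit; and (3) the resulting bounds on distortion, together with bounds that match up to logarithms at individual distance scales.

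Section~\ref{s:pre} fixes the notation. Section~\ref{s:approach} describes the distributions from which the embeddings are built, and Section~\ref{s:hard} constructs the graphs used in the lower bound. The main results are stated in Section~\ref{s:main}, and Section~\ref{s:disc} sets out what remains open. All proofs are in Appendix~\ref{s:proofs}.

\section{Preliminaries}\label{s:pre}

Graphs are simple and undirected, with vertex set $[n]=\{1,\dots,n\}$. We write $A_G$ for the adjacency matrix of $G$ and $\Gn$ for the set of isomorphism classes. Throughout, $n$ is sufficiently large, logarithms are natural, and $c,C$ denote positive absolute constants whose values may change. We consider two metrics on $\Gn$:
\begin{enumerate}
\item The \emph{edit distance}
\[
d(G,H)=\min_{\pi\in S_n}\ \sum_{u<v}\bigl|A_G(u,v)-A_H(\pi u,\pi v)\bigr|.
\]
This is a path metric, so a Lipschitz bound need only be checked on pairs at distance one.
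\item The \emph{Procrustes distance}
\[
d_F(G,H)=\min_{\pi\in S_n}\Bigl(\sum_{u,v}\bigl(A_G(u,v)-A_H(\pi u,\pi v)\bigr)^2\Bigr)^{1/2}.
\]
This formula also applies to weighted graphs. On $\Gn$ it gives $d_F=\sqrt{2d}$.
\end{enumerate}

\begin{definition}[Distortion]
For a metric space $(X,\rho)$, let $c_p(X,\rho)$ be the infimum of those $D$ for which some $f:X\to L_p$ satisfies
\[
\rho(x,y)/D\le\|f(x)-f(y)\|_p\le\rho(x,y)\qquad\text{for all }x,y\in X.
\]
\end{definition}

We use two standard facts. For $1\le p\le2$, the space $L_2$ embeds isometrically into $L_p$ and $L_p$ into $L_1$, so $c_1\le c_p\le c_2$. Also, $L_1$ with the metric $\|x-y\|_1^{1/2}$ embeds isometrically into Hilbert space.

The next result says that a fractional correspondence between vertices is nearly as good as a bijection. It is due to Pikhurko (2010), and we include its short proof.

\begin{prop}\label{p:overlay}
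Let $(u,v)$ be a random element of $[n]^2$ with both marginals uniform, and let $(u',v')$ be an independent copy. Then
\[
\frac{2\,d(G,H)}{n^2}\le3\,\E\bigl|A_G(u,u')-A_H(v,v')\bigr|.
\]
\end{prop}

\section{Embedding Approach}\label{s:approach}

We treat one distance scale at a time. At each scale a graph is replaced by the distribution of a random observation of it. We write $\TV$ for total variation distance.

\begin{definition}[Sketch]
A sketch assigns to each $G\in\Gn$ a probability measure $P_G$ on a common space. It has \emph{sensitivity} $\eta$ if $\TV(P_G,P_H)\le\eta$ whenever $d(G,H)=1$. It has \emph{resolution} $r$ if $\TV(P_G,P_H)\ge1/2$ whenever $d(G,H)\ge r$.
\end{definition}

\subsection{Sampling from a Random Labelling}

The simplest way to remove the labels is to randomise them.

\begin{definition}[Erasure sketch]
Relabel $G$ by a uniformly random permutation. Select each pair of labels independently with probability $\lambda$. Output the selected pairs, and for each of them whether it is an edge.
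\end{definition}

\begin{prop}\label{p:erasure}
Let $r\ge2n\log n$ and $\lambda=2n\log n/r$. The erasure sketch has resolution $r$ and sensitivity $\lambda$.
\end{prop}

The factor $n\log n$ is the entropy of the hidden permutation: the sample must be large enough to rule out every labelling of a distant graph. Used at all scales, this sketch gives Euclidean distortion of order $n^{3/2}$, up to logarithms. To do better we need a labelling with less entropy.

\subsection{Sampling from an Anchored Representation}

Let $a=(a_1,\dots,a_m)$ be a sequence of vertices, called \emph{anchors}, with repetitions allowed. The \emph{signature} of a vertex $v$ is the word
\[
\sigma(v)=\bigl(A_G(v,a_1),\dots,A_G(v,a_m)\bigr)\in\{0,1\}^m.
\]
For a binary word $w$ of length at most $m$, let $V_w$ be the set of vertices whose signature begins with $w$.

Sorting the vertices by signature would give a labelling of low entropy. That labelling is unstable, because moving one vertex may shift all the others. We index the vertices by points of a cube instead.

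\begin{definition}[Anchored representation]\label{d:anchored}
Given $\omega\in[0,1)^m$, build a word as follows, starting from the empty word. At step $j$, if the current word is $w$, append $0$ when $\omega_j<|V_{w0}|/|V_w|$ and append $1$ otherwise. Call the final word $w(\omega)$. Define $W_{G,a}(\omega,\omega')$ to be the average of $A_G(v,v')$ over $v\in V_{w(\omega)}$ and $v'\in V_{w(\omega')}$.
\end{definition}

The procedure never enters an empty class. For uniform $\omega$, it passes through the word $w$ with probability $|V_w|/n$. Hence a uniform element of $V_{w(\omega)}$ is a uniform vertex of $G$. The function $W_{G,a}$ takes values in $[0,1]$, and it is unchanged when $G$ and $a$ are relabelled together. Its norms are taken with respect to Lebesgue measure.

To measure what is lost by averaging, put
\[
\rho_G(u,v)=\sum_{x\in[n]}|A_G(u,x)-A_G(v,x)|.
\]
Let $\Delta_j(G,a)$ be the largest value of $\rho_G(u,v)$ over pairs whose signatures agree in the first $j$ positions. We call $a$ \emph{good} for $G$ if $\Delta_m(G,a)\le3n\log n/m$. With good anchors, distant graphs have distant representations.

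\begin{prop}\label{p:faithful}
A uniformly random $a\in[n]^m$ is good for $G$ with probability at least $1-1/n$. If $a$ is good for $G$ and $b\in[n]^m$ is good for $H$, then
\[
\|W_{G,a}-W_{H,b}\|_1\ge\frac{2\,d(G,H)}{3n^2}-\frac{12\log n}{m}.
\]
\end{prop}

A single edit changes a fraction $2/n^2$ of the adjacency matrix. The next result, which is the main step in the upper bounds, says that the anchored representation is almost as stable on average.

\begin{prop}\label{p:stable}
If the labelled graphs $G$ and $G'$ differ in one pair, and $a\in[n]^m$ is uniformly random, then
\[
\E\,\|W_{G,a}-W_{G',a}\|_1\le\frac{C\log^2n\,\log(2m)}{n^2}.
\]
\end{prop}

The hidden choice now has entropy $m\log n$, so a smaller sample suffices.

\begin{definition}[Anchored sketch]
Draw $a\in[n]^m$ uniformly. Independently, draw $m^2$ independent \emph{tests} $(\omega,\omega',t)$, each uniform on $[0,1)^m\times[0,1)^m\times[0,1)$. Output the tests, and for each of them whether $t<W_{G,a}(\omega,\omega')$. The anchors are not part of the output.
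\end{definition}

\begin{prop}\label{p:anchored}
Let $n\le r\le n^2$ and $m=\lceil21n^2\log n/r\rceil$. The anchored sketch has resolution $r$ and sensitivity $Cn^2\log^5n/r^2$.
\end{prop}

\section{Graphs that Resist Embedding}\label{s:hard}

In this section we encode the right-hand side of a sparse system of linear equations as a graph. Two classical ingredients are needed.
\begin{enumerate}
\item \emph{A low-density parity-check matrix} (Gallager, 1963). There is $\delta>0$ such that, for every large multiple $k$ of $6$, some binary matrix with $k/2$ rows and $k$ columns has three ones in each column, six ones in each row, and no nonempty set of at most $\delta k$ columns summing to zero over $\F_2$. Let $I$ and $J$ be disjoint sets indexing its rows and columns, and let $N(j)\subset I$ be the support of column $j$. Define $T:\F_2^I\to\F_2^J$ by $(Tx)_j=\sum_{i\in N(j)}x_i$.
\item \emph{An expander} (see Hoory et al., 2006). There is a graph $R$ on $I\cup J$, of maximum degree at most $C$, in which at least $c|S|$ edges leave every set $S$ containing at most half of the vertices.
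\end{enumerate}

By greedy colouring, choose $\chi:I\cup J\to\{1,\dots,C\}$ so that the $R$-neighbours of each index have distinct colours, and so that $I$ and $J$ use disjoint sets of colours.

\begin{definition}[Parity graph]
For $z\in\F_2^J$, the graph $G(z)$ consists of:
\begin{enumerate}
\item a \emph{hub} $h_v$ for each $v\in I\cup J$, with $h_v$ and $h_{v'}$ adjacent when $vv'$ is an edge of $R$;
\item two vertices $(i,0)$ and $(i,1)$ for each $i\in I$, both adjacent to $h_i$;
\item a vertex $(j,\alpha)$ for each $j\in J$ and $\alpha\in\F_2^{N(j)}$, adjacent to $(i,\alpha_i)$ for every $i\in N(j)$, and adjacent to $h_j$ exactly when $\sum_i\alpha_i=z_j$;
\item leaves attached to each hub $h_v$ so as to make its degree $L+\chi(v)$, where the constant $L$ exceeds every degree produced by the first three items;
\item isolated vertices that bring the number of vertices to $n$.
\end{enumerate}
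\end{definition}

The first four items use at most $Ck$ vertices, so we may choose $k\ge cn$. The maximum degree of $G(z)$ is bounded by an absolute constant $D_0$. Each $h_j$ has four neighbours of the form $(j,\alpha)$, whatever the value of $z_j$, so the vertex set does not depend on $z$. Writing $e_j$ for the $j$th unit vector, we have
\begin{equation}\label{e:step}
d\bigl(G(z),G(z+e_j)\bigr)\le8.
\end{equation}

The first property of this family is that an isomorphism invariant varies almost as much over one such step as it does over the whole family.

\begin{prop}\label{p:poincare}
Let $z,z'\in\F_2^J$ and $j\in J$ be independent and uniform. For $p\in\{1,2\}$ and every $f:\Gn\to L_p$,
\[
\E\,\|f(G(z))-f(G(z'))\|_p^p\le\frac1{2\delta}\,\E\,\|f(G(z))-f(G(z+e_j))\|_p^p.
\]
\end{prop}

The second property is that most members of the family are far apart. A direct union bound cannot prove this, because there are $n!$ relabellings and only $2^k$ graphs. The expander and the colours reduce the number of relevant possibilities.

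\begin{prop}\label{p:far}
There is an absolute constant $\varepsilon>0$ such that, for every $z$, at most $2^{3k/4}$ vectors $z'$ satisfy $d(G(z),G(z'))\le\varepsilon k$.
\end{prop}

\section{The Distortion of Graph Space}\label{s:main}

We can now state the main result.

\begin{prop}[Edit distance]\label{p:main}
For every $1\le p\le2$,
\[
cn\le c_p(\Gn,d)\le Cn\log^3n,\qquad\text{and moreover}\qquad c_1(\Gn,d)\le Cn\log n\log\log n.
\]
For each fixed $D\ge D_0$, the subspace of graphs of maximum degree at most $D$ has $L_p$ distortion $\Theta(n)$.
\end{prop}

For graphs of bounded degree, the order $n$ is attained by sending distinct isomorphism classes to distinct unit vectors. Thus no graph kernel or neural representation, with Euclidean or $L_1$ distance on its output, has asymptotically smaller worst-case distortion on this class than the map that records only whether two graphs are isomorphic.

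\begin{prop}[Procrustes distance]\label{p:procrustes}
We have
\[
c\sqrt n\le c_2(\Gn,d_F)\le C\sqrt{n\log n\log\log n}.
\]
In particular, the space of unlabelled weighted graphs on $n$ vertices has Euclidean distortion at least $c\sqrt n$.
\end{prop}

The last result shows that the sensitivity $n^2/r^2$ in Proposition~\ref{p:anchored} is the correct one, up to logarithms, at individual scales.

\begin{prop}[Individual scales]\label{p:scales}
There are absolute constants $c_0,c>0$ with the following property. Let $n=tn_0$, where $t$ and $n_0$ are positive integers and $n_0$ is sufficiently large, and let $r=c_0n^2/n_0$. Every sketch on $\Gn$ with resolution $r$ and sensitivity $\eta$ has $\eta\ge cn^2/r^2$.
\end{prop}

\section{Discussion}\label{s:disc}

The results answer both questions of Section~\ref{s:intro} up to logarithmic factors. Separating pairs at distance $r$ in $L_1$ costs a factor $r\eta$. For $r\ge n$, Propositions~\ref{p:anchored} and~\ref{p:scales} place this factor at about $n^2/r$. Graphs that differ in a constant fraction of all pairs can therefore be separated with polylogarithmic loss, while graphs that differ by a constant number of edges per vertex force a linear loss.

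The results have three limitations. First, the order of the distortion is determined exactly only for bounded degree. For general graphs a gap of $\log n\log\log n$ remains in $L_1$, and one of $\log^3n$ in $L_2$. Second, for weighted graphs we prove only the lower bound. Third, our embeddings have very large dimension, and we make no claim that they can be computed efficiently. Computing distances in any embedding of finite distortion is at least as hard as testing isomorphism.

Natural next questions are: i) whether $c_1(\Gn,d)=\Theta(n)$, which by Proposition~\ref{p:anchored} depends only on distances between $n$ and $n\log^5n$; and ii) how the distortion behaves on classes such as planar graphs, which exclude the expanders used in Section~\ref{s:hard}.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Babai, L., Erd\H{o}s, P. and Selkow, S. M. (1980). Random graph isomorphism. \emph{SIAM Journal on Computing} 9.
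\item Blum-Smith, B., Derksen, H., Mixon, D. G., Qaddura, Y. and Vose, B. (2025). Estimating the Euclidean distortion of an orbit space. Preprint.
\item Bourgain, J. (1985). On Lipschitz embedding of finite metric spaces in Hilbert space. \emph{Israel Journal of Mathematics} 52.
\item Bourgain, J. and Kalai, G. (1997). Influences of variables and threshold intervals under group symmetries. \emph{Geometric and Functional Analysis} 7.
\item Cai, J.-Y., F\"urer, M. and Immerman, N. (1992). An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica} 12.
\item Eriksson-Bique, S. (2018). Quantitative bi-Lipschitz embeddings of bounded-curvature manifolds and orbifolds. \emph{Geometry \& Topology} 22.
\item Fischer, E. and Matsliah, A. (2008). Testing graph isomorphism. \emph{SIAM Journal on Computing} 38.
\item Gallager, R. G. (1963). \emph{Low-Density Parity-Check Codes}. MIT Press.
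\item Hoory, S., Linial, N. and Wigderson, A. (2006). Expander graphs and their applications. \emph{Bulletin of the American Mathematical Society} 43.
\item Jain, B. J. and Obermayer, K. (2009). Structure spaces. \emph{Journal of Machine Learning Research} 10.
\item Khot, S. and Naor, A. (2006). Nonembeddability theorems via Fourier analysis. \emph{Mathematische Annalen} 334.
\item Kleinberg, J. and Tardos, \'E. (2002). Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{Journal of the ACM} 49.
\item Kolaczyk, E. D., Lin, L., Rosenberg, S., Walters, J. and Xu, J. (2020). Averages of unlabeled networks: geometric characterization and asymptotic behavior. \emph{Annals of Statistics} 48.
\item Kushilevitz, E., Ostrovsky, R. and Rabani, Y. (2000). Efficient search for approximate nearest neighbor in high dimensional spaces. \emph{SIAM Journal on Computing} 30.
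\item O'Donnell, R., Wright, J., Wu, C. and Zhou, Y. (2014). Hardness of robust graph isomorphism, Lasserre gaps, and asymmetry of random graphs. \emph{Proceedings of SODA}.
\item Pikhurko, O. (2010). An analytic approach to stability. \emph{Discrete Mathematics} 310.
\item Sanfeliu, A. and Fu, K.-S. (1983). A distance measure between attributed relational graphs for pattern recognition. \emph{IEEE Transactions on Systems, Man, and Cybernetics} 13.
\end{list}

\appendix
\section{Proofs}\label{s:proofs}

\begin{proof}[Proof of Proposition~\ref{p:overlay}]
By Birkhoff's theorem there is a random permutation $\pi$, independent of $u$, such that $(u,\pi u)$ has the law of $(u,v)$. Let $\pi'$ and $\pi''$ be independent copies of $\pi$, and let $\beta$ be the expectation in the statement. Comparing each of the two entries below with $A_G(u,u')$ gives
\[
\E\,\rho_H(\pi u,\pi'u)/n=\E\bigl|A_H(\pi u,\pi''u')-A_H(\pi'u,\pi''u')\bigr|\le2\beta.
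\]
Given $(u,\pi,\pi')$, the vertex $\pi u'$ is uniform. Hence
\[
\E\bigl|A_G(u,u')-A_H(\pi u,\pi u')\bigr|
\le\E\bigl|A_G(u,u')-A_H(\pi'u,\pi u')\bigr|+\E\,\rho_H(\pi u,\pi'u)/n\le3\beta.
\]
The left side is at least $2d(G,H)/n^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:erasure}]
If two labelled graphs differ in one pair, use the same permutation and the same selected pairs for both. The outputs then differ with probability $\lambda$.

Now let $d(G,H)\ge r$, and let $B$ be the set of outputs consistent with some labelling of $H$. Then $P_H(B)=1$. Any labelling of $G$ differs from any labelling of $H$ in at least $r$ pairs. Therefore $P_G(B)\le n!\,e^{-\lambda r}\le n^{-n}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:faithful}]
The signatures of $u$ and $v$ agree in the first $j$ positions with probability $(1-\rho_G(u,v)/n)^j$. A union bound gives
\begin{equation}\label{e:tail}
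\Pr\{\Delta_j(G,a)>t\}\le n^2e^{-tj/n}.
\end{equation}
Taking $j=m$ and $t=3n\log n/m$ proves the first statement.

For the second, draw $\omega$ uniformly. Let $u$ be a uniform vertex of the class that $\omega$ selects in $(G,a)$, and let $v$ be a uniform vertex of the class that it selects in $(H,b)$. Both $u$ and $v$ are uniform on $[n]$. Let $(\omega',u',v')$ be an independent copy of $(\omega,u,v)$.

Resample $u$ and $u'$ independently within their classes, obtaining $\tilde u$ and $\tilde u'$. By Jensen's inequality,
\begin{align*}
\E\bigl|A_G(u,u')-W_{G,a}(\omega,\omega')\bigr|
&\le\E|A_G(u,u')-A_G(\tilde u,u')|+\E|A_G(\tilde u,u')-A_G(\tilde u,\tilde u')|\\
&=2\,\E\rho_G(u,\tilde u)/n\le6\log n/m.
\end{align*}
The equality holds because $(u,\tilde u)$ and $(u',\tilde u')$ are independent and all four vertices are uniform. The same bound holds for $H$. Thus
\[
\E|A_G(u,u')-A_H(v,v')|\le\|W_{G,a}-W_{H,b}\|_1+12\log n/m,
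\]
and Proposition~\ref{p:overlay} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:stable}]
The proof has two parts. The first shows that changing a signature redirects few points $\omega$. The second bounds the effect of these redirections on the representation.

\medskip\noindent\underline{Part 1.}
The procedure in Definition~\ref{d:anchored} makes sense for any nonempty multiset of words of length $m$. Take a multiset of $n$ words, and remove one copy of a word $s$. Run the procedure on both multisets with the same uniform $\omega$. We claim that the results differ with probability at most $\log n/(n-1)$.

Let $n_j$ count the words of the larger multiset that agree with $s$ in the first $j$ positions, so that $n=n_0\ge\dots\ge n_m\ge1$. The two runs can separate only at a prefix of $s$, since their thresholds agree elsewhere. The run on the smaller multiset reaches the prefix of length $j$ with probability $(n_j-1)/(n-1)$. If $n_j\ge2$, the two thresholds at that prefix differ by
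\[
\frac{n_{j+1}}{n_j}-\frac{n_{j+1}-1}{n_j-1}=\frac{n_j-n_{j+1}}{n_j(n_j-1)}.
\]
The probability of separating is therefore at most
\[
\frac1{n-1}\sum_{j=0}^{m-1}\frac{n_j-n_{j+1}}{n_j}
\le\frac1{n-1}\sum_{j=0}^{m-1}\log\frac{n_j}{n_{j+1}}\le\frac{\log n}{n-1},
\]
as claimed.

\medskip\noindent\underline{Part 2.}
Let $G$ and $G'$ differ in the pair $\{x,y\}$, and fix $a$. Write $V'_w$ and $w'(\omega)$ for the classes and words defined by $(G',a)$. Let $\widetilde W(\omega,\omega')$ be the average of $A_G$ over $V'_{w'(\omega)}\times V'_{w'(\omega')}$. Averaging contracts the $L_1$ norm, so
\begin{equation}\label{e:direct}
\|\widetilde W-W_{G',a}\|_1\le2/n^2.
\end{equation}
If no anchor lies in $\{x,y\}$, then $\widetilde W=W_{G,a}$. Otherwise, let $\tau$ be the first index with $a_\tau\in\{x,y\}$. Only the signatures of $x$ and $y$ can change, and only in positions $\tau$ and later. Each change is a removal followed by an insertion, so Part 1 gives
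\[
\Pr\{w(\omega)\ne w'(\omega)\}\le4\log n/(n-1).
\]

Given $\omega$, draw $v$ uniformly from $V_{w(\omega)}$ and $v'$ uniformly from $V'_{w'(\omega)}$, coupled to agree as often as possible. When both words equal $w$, the two vertices differ with probability at most $|V_w\triangle V'_w|/|V_w|$. That case has probability at most $|V_w|/n$, and the sum of $|V_w\triangle V'_w|$ over words of length $m$ is at most $4$. Hence
\[
\Pr\{v\ne v'\}\le\frac{4\log n}{n-1}+\frac4n\le\frac{C\log n}n.
\]
The two runs agree during their first $\tau-1$ steps. So the signatures of $v$ and $v'$ in $G$ agree in the first $\tau-1$ positions, and $\rho_G(v,v')\le\Delta_{\tau-1}(G,a)$.

Let $(u,u')$ be an independent copy of $(v,v')$. All four vertices are uniform. By Jensen's inequality and the triangle inequality,
\begin{equation}\label{e:reroute}
\|W_{G,a}-\widetilde W\|_1\le\E|A_G(v,u)-A_G(v',u')|
\le\frac{2\,\E\rho_G(v,v')}n\le\frac{C\log n}{n^2}\,\Delta_{\tau-1}(G,a).
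\end{equation}

It remains to average over $a$. Integrating \eqref{e:tail} gives $\E\Delta_j\le(2\log n+1)n/j$ for $j\ge1$. Since also $\Delta_0\le n$, we have $\E\Delta_{j-1}\le6n\log n/j$ for all $j\ge1$. The event $\tau=j$ implies $a_j\in\{x,y\}$, and the latter event has probability $2/n$ and is independent of $\Delta_{j-1}$. Therefore
\[
\sum_{j=1}^m\E\bigl[\mathbf 1\{\tau=j\}\,\Delta_{j-1}\bigr]
\le\sum_{j=1}^m\frac{12\log n}j\le C\log n\,\log(2m).
\]
Combining this with \eqref{e:direct} and \eqref{e:reroute} proves the result.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:anchored}]
The law of $W_{G,a}$ depends only on the isomorphism class of $G$, so the sketch is well defined. A single test distinguishes two $[0,1]$-valued functions $W$ and $W'$ with probability $\|W-W'\|_1$.

For graphs that differ in one pair, use the same anchors and the same tests. We have $m\le22n^2\log n/r\le22n\log n$. By Proposition~\ref{p:stable}, the outputs differ with probability at most
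\[
m^2\cdot C\log^3n/n^2\le Cn^2\log^5n/r^2.
\]

Now let $d(G,H)\ge r$, so that $d(G,H)\ge21n^2\log n/m$. If $a$ is good for $G$ and $b$ is good for $H$, Proposition~\ref{p:faithful} gives $\|W_{G,a}-W_{H,b}\|_1\ge2\log n/m$. These two functions then agree on all $m^2$ tests with probability at most $n^{-2m}$.

Let $B$ be the set of outputs consistent with $W_{H,b}$ for some $b$ that is good for $H$. There are at most $n^m$ such $b$. Hence $P_H(B)\ge1-1/n$, while $P_G(B)\le1/n+n^{-m}$. It follows that $\TV(P_G,P_H)\ge1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:poincare}]
For $x\in\F_2^I$, consider the map
\[
(i,b)\mapsto(i,b+x_i),\qquad(j,\alpha)\mapsto(j,\alpha+x|_{N(j)})
\]
that fixes all other vertices. It is an isomorphism from $G(z)$ to $G(z+Tx)$. So $g(z)=f(G(z))$ satisfies $g(z+Tx)=g(z)$.

Let $p=2$, and expand $g(z)=\sum_{S\subset J}\hat g(S)(-1)^{\sum_{j\in S}z_j}$. By the invariance, $\hat g(S)=0$ unless $\sum_{j\in S}(Tx)_j=0$ for all $x$. This condition says that the columns in $S$ sum to zero, so it forces $S=\emptyset$ or $|S|>\delta k$. By Parseval's identity,
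\[
\E\|g(z)-g(z+e_j)\|_2^2=\frac4k\sum_S|S|\,\|\hat g(S)\|_2^2
\ge4\delta\sum_{S\ne\emptyset}\|\hat g(S)\|_2^2
=2\delta\,\E\|g(z)-g(z')\|_2^2.
\]
For $p=1$, compose $f$ with an isometric embedding of $(L_1,\|\cdot\|_1^{1/2})$ into Hilbert space.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:far}]
Fix $z$ and a small $\varepsilon>0$. Implied constants do not depend on $\varepsilon$. Suppose that a bijection $\pi$ carries $G(z)$ to $G(z')$ with at most $\varepsilon k$ mismatched pairs. We show that $z'$ has a short description.

Call a vertex \emph{clean} if $\pi$ maps its neighbourhood in $G(z)$ onto the neighbourhood of its image in $G(z')$. All but $2\varepsilon k$ vertices are clean, and $\pi$ preserves the degree of a clean vertex. Call $v\in I\cup J$ \emph{intact} if $h_v$ and all its neighbours are clean. Since degrees are bounded, only $O(\varepsilon k)$ indices are not intact.

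Delete those indices from $R$. Every edge that leaves a remaining component ends at a deleted index. By expansion, the components containing at most half of $I\cup J$ have total size $O(\varepsilon k)$. So, for small $\varepsilon$, one component $U$ contains all but $O(\varepsilon k)$ indices.

Hubs are the only vertices of degree greater than $L$, and the degree of a hub determines its colour. Thus for $v\in U$ we have $\pi(h_v)=h_{\varphi(v)}$, where $\varphi$ is injective and preserves colours. In particular, $\varphi$ maps $U\cap I$ into $I$ and $U\cap J$ into $J$. If $v,v'\in U$ are adjacent in $R$, then $\varphi(v')$ is the unique $R$-neighbour of $\varphi(v)$ with colour $\chi(v')$. Since $U$ is connected, $\varphi$ is determined by $U$ and by its value at the least element of $U$, in some fixed order.

Let $i\in U\cap I$. The neighbours of $h_i$ with degree between $2$ and $L$ are exactly $(i,0)$ and $(i,1)$, and the corresponding statement holds for $h_{\varphi(i)}$. Hence there is $x_i\in\F_2$ with
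\[
\pi(i,b)=(\varphi(i),b+x_i)\qquad\text{for }b\in\F_2.
\]
Put $x_i=0$ for $i\in I\setminus U$.

Now let $j\in U\cap J$ satisfy $N(j)\subset U$. All but $O(\varepsilon k)$ elements of $J$ are of this kind. Choose $\alpha$ with parity $z_j$. The vertex $(j,\alpha)$ is a clean neighbour of $h_j$ of degree four. Its image is therefore a vertex $(\varphi(j),\alpha')$ in which $\alpha'$ has parity $z'_{\varphi(j)}$. Comparing the other three neighbours gives
\[
\{(i',\alpha'_{i'}):i'\in N(\varphi(j))\}=\{(\varphi(i),\alpha_i+x_i):i\in N(j)\}.
\]
Summing the second coordinates, we obtain
\[
z'_{\varphi(j)}=z_j+(Tx)_j.
\]

So $z'$ is determined by the set $U$, one value of $\varphi$, the vector $x\in\F_2^I$, and $O(\varepsilon k)$ further bits. The number of possible $z'$ is at most
\[
2^{O(\varepsilon\log(1/\varepsilon))k}\cdot2k\cdot2^{k/2}\cdot2^{O(\varepsilon k)}.
\]
This is at most $2^{3k/4}$ when $\varepsilon$ is a sufficiently small constant and $k$ is large.
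\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:main}]
\underline{Lower bound.} Let $f$ map the parity graphs into $L_1$, with $d/K\le\|f(G)-f(H)\|_1\le d$, where $d=d(G,H)$. Proposition~\ref{p:poincare} involves only the values of $f$ on these graphs. Together with \eqref{e:step} and Proposition~\ref{p:far}, it gives
\[
(1-2^{-k/4})\,\frac{\varepsilon k}K\le\E\|f(G(z))-f(G(z'))\|_1\le\frac4\delta.
\]
Hence $K\ge cn$. The parity graphs have maximum degree at most $D_0$, so the bound applies to the bounded-degree subspace. That subspace has diameter at most $Dn$, so an equilateral embedding of it has distortion at most $Dn$.

\medskip\noindent\underline{Upper bounds.} Consider the scales $r_i=2^{i+1}n\log n$, for those $i\ge0$ with $r_i\le n^2$. By Propositions~\ref{p:erasure} and~\ref{p:anchored}, there is a sketch with resolution $r_i$ and sensitivity
\[
\eta_i=\min\Bigl\{\frac{2n\log n}{r_i},\ \frac{Cn^2\log^5n}{r_i^2}\Bigr\}.
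\]
Let $q_{i,G}$ be the density of its measure $P_G$ with respect to $\sum_{H\in\Gn}P_H$, and let $\mathbf e_G$ be the unit vector indexed by the isomorphism class of $G$. Define maps into an $L_1$-sum and an $L_2$-sum, respectively, by
\[
\Phi(G)=r_0\mathbf e_G\oplus\bigoplus_ir_i\,q_{i,G},\qquad
\Psi(G)=r_0\mathbf e_G\oplus\bigoplus_ir_i\sqrt{q_{i,G}}.
\]
For probability densities $q,q'$ at total variation distance $\theta$, we have $\|q-q'\|_1=2\theta$ and $\theta^2\le\|\sqrt q-\sqrt{q'}\|_2^2\le2\theta$.

Both maps place any two graphs at distance at least $d(G,H)/4$. If $0<d(G,H)<r_0$, the first summand ensures this. Otherwise some $r_i$ lies in $(d(G,H)/2,\,d(G,H)]$, and the corresponding summand contributes at least $r_i/2$.

Now let $d(G,H)=1$. There are $O(\log n)$ scales, so
\[
\|\Psi(G)-\Psi(H)\|_2^2\le2r_0^2+2\sum_ir_i^2\eta_i\le Cn^2\log^6n.
\]
Only $O(\log\log n)$ scales satisfy $r_i\le n\log^4n$, so
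\begin{align*}
\|\Phi(G)-\Phi(H)\|_1
&\le2r_0+\sum_{r_i\le n\log^4n}4n\log n+\sum_{r_i>n\log^4n}\frac{Cn^2\log^5n}{r_i}\\
&\le Cn\log n\log\log n.
\end{align*}
Since $d$ is a path metric, these estimates bound the Lipschitz constants of $\Psi$ and $\Phi$. The remaining values of $p$ follow from $c_1\le c_p\le c_2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:procrustes}]
Since $d_F=\sqrt{2d}$, composing $\Phi$ with an isometric embedding of $(L_1,\|\cdot\|_1^{1/2})$ into Hilbert space gives the upper bound. Conversely, suppose that $d_F/K\le\|f(G)-f(H)\|_2\le d_F$ for all pairs. By \eqref{e:step} and Propositions~\ref{p:poincare} and~\ref{p:far},
\[
(1-2^{-k/4})\,\frac{2\varepsilon k}{K^2}\le\E\|f(G(z))-f(G(z'))\|_2^2\le\frac8\delta.
\]
Hence $K\ge c\sqrt n$. The space of weighted graphs contains $(\Gn,d_F)$ isometrically.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:scales}]
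Construct the parity graphs on $n_0$ vertices. Let $G_t(z)$ be obtained from $G(z)$ by replacing each vertex by $t$ copies and each edge by a complete bipartite graph. The isomorphism class of $G_t(z)$ depends only on that of $G(z)$, and \eqref{e:step} gives $d(G_t(z),G_t(z+e_j))\le8t^2$.

A bijection between the vertices of $G_t(z)$ and $G_t(z')$ induces a coupling of two uniform elements of $[n_0]$. Applying Proposition~\ref{p:overlay} to this coupling yields
\[
d(G_t(z),G_t(z'))\ge t^2\,d(G(z),G(z'))/3.
\]
By Proposition~\ref{p:far}, with probability at least $1/2$ this is at least $\varepsilon kt^2/3$. That quantity is at least $c_0n_0t^2=r$ for a suitable absolute constant $c_0$.

Total variation is an $L_1$ metric. Proposition~\ref{p:poincare} therefore gives
\[
\frac14\le\E\,\TV\bigl(P_{G_t(z)},P_{G_t(z')}\bigr)\le\frac{8t^2\eta}{2\delta}.
\]
Since $r=c_0nt$, we conclude that $\eta\ge\delta/(16t^2)=\delta c_0^2n^2/(16r^2)$.
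\end{proof}

\end{document}
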